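\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\sma}{\wedge}
\newcommand{\ra}{\longrightarrow}
\newcommand{\mc}{\mathcal}
\newcommand{\ti}{\widetilde}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\im}{\operatorname{im}}

\title{Power operations and the Adams filtration of the cokernel of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the cokernel of $J$ in the mod $p$ Adams spectral sequence of the sphere, at every prime $p$. We prove that a nonzero element of the $d$th stable stem which vanishes $K(1)$-locally has filtration at most $d/(2p^2-2)$ plus a constant. For $p\geq 5$ this is best possible up to the value of the constant. The proof uses power operations built from finite sets. It also gives a Kahn--Priddy theorem with control of the filtration, and it extends to all finite spectra.
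\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The mod $p$ Adams spectral sequence attaches to each $p$-local stable homotopy class a number, its Adams filtration. In geometric problems one can often bound this number from below for a class that cannot be computed directly. This is how Burklund, Hahn, and Senger identified the boundaries of highly connected manifolds \cite{bhs}.

To use such a bound, one needs to know that classes of high filtration are detected by $K$-theory. The relevant map is
\begin{equation}\label{unit}
\pi_d\Sph_{(p)} \ra \pi_d\LK\Sph .
\end{equation}
Its target is known. In positive degrees it accounts for the image of $J$ and, when $p=2$, for Adams' $\mu$-family. The kernel of \eqref{unit} is the part of the $d$th stem that we do not understand. We call it the \emph{cokernel of $J$} and write it $\Cok_d$.

\begin{question}\label{main_question}
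How large can the Adams filtration of a nonzero element of $\Cok_d$ be?
\end{question}

Following \cite{bhs}, let $\Gamma_p(d)$ be the largest such filtration, or $0$ if $\Cok_d=0$. The vanishing lines of Adams and Liulevicius give $\Gamma_p(d)\leq d/(2p-2)+O(1)$. Using connective $K$-theory resolutions, Davis and Mahowald \cite{dm} at $p=2$ and Gonz\'alez \cite{gonzalez} at odd primes proved
\[ \Gamma_2(d)\leq \frac{3}{10}\,d+O(\log d), \qquad \Gamma_p(d)\leq \frac{2p-1}{(2p-2)(p^2-p-1)}\,d+O(\log d). \]
Burklund \cite[Appendix B]{bhs} lowered the slope further, to
\[ \Gamma_p(d)\leq \frac{2p-1}{(2p-2)(2p^2-2)}\,d+o(d), \]
which at $p=2$ is $d/4+o(d)$. The $v_2$-periodic families suggest that the true slope is $1/(2p^2-2)$.

Much more is known about the Moore spectrum $\Sph/p$. There, everything above a straight line is detected $K(1)$-locally. At odd primes this comes from the work of Miller \cite{miller}. At $p=2$ it was announced by Mahowald \cite{mahowald}, with slope $1/5$, and proved in \cite{bhs,chang}. The result passes to $\Sph/p^k$, but the intercept grows with $k$, so it does not give a line for the sphere. We obtain such a line, with the expected slope.

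\begin{thm}\label{main}
For every prime $p$ there is a constant $c_p$ such that
\[ \Gamma_p(d)\leq \frac{d}{2p^2-2}+c_p \qquad\text{for all } d\geq 0. \]
\end{thm}

In outline, the argument runs as follows. The results on Moore spectra show that an element of $\Cok_d$ lying far above the line is $p^2$ times another such element. So it is enough to show that $p^2$ kills all of them. Let $V=C_p\times C_p$. The construction $X\mapsto X^V/V$ on finite sets defines an operation $\sigma$ on the stable stems, and a count of fixed points shows that $\sigma$ is invertible on $\Cok_d$. On the other hand, the classical Brauer relation among the permutation representations of $V$ makes $p^2\sigma$ factor through the homotopy of a spectrum that has no classes above the line in high degrees. This factorization is not induced by a map of spectra. We show that it nevertheless lowers Adams filtration by at most two.

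Comparison with the $\beta$-family shows that nothing is lost in this argument except a constant.

\begin{cor}\label{sharp}
If $p\geq 5$ then $0<\limsup_{d\to\infty}\bigl(\Gamma_p(d)-d/(2p^2-2)\bigr)<\infty$.
\end{cor}

Theorem \ref{main} also holds with the sphere replaced by any finite spectrum.

\begin{thm}\label{finite}
For every finite $p$-local spectrum $X$ there is a constant $c$ such that each nonzero element in the kernel of $\pi_dX\to\pi_d\LK X$ has Adams filtration at most $d/(2p^2-2)+c$.
\end{thm}

Two steps of the proof may be useful elsewhere. The first concerns the stable James--Hopf invariant, and the second concerns the operation $\sigma$.

\begin{prop}\label{filtration}
Let $B$ be a point or $BC_p$, and let $d\geq 1$. The James--Hopf invariant
\[ j:\pi_d\Sigma^\infty_+B\ra \pi_d\Sigma^\infty_+(B^p)_{hC_p} \]
lowers Adams filtration by at most one.
\end{prop}

\begin{prop}\label{unipotent}
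For $d\geq 2$, every element of $\Cok_d$ is killed by a power of $1-\sigma$. In particular $\sigma$ is injective on $\Cok_d$.
\end{prop}

The study of such operations through finite sets goes back to Kahn and Priddy \cite{kp} and Segal \cite{segal}. The desuspension used for Proposition \ref{filtration} is the one in Jones' proof of the Kahn--Priddy theorem \cite{jones}. Our thick subcategory arguments follow Hopkins, Palmieri, and Smith \cite{hps} and \cite{bhs}.

The paper is arranged as follows. In \S\ref{consequences} we give two consequences and two questions. In \S\ref{towers} we collect the vanishing lines that we need. In \S\ref{norms} we construct the operations and prove Proposition \ref{filtration}. In \S\ref{combinatorial} we compute them on Burnside rings and prove Proposition \ref{unipotent}. In \S\ref{proof} we prove Theorem \ref{main}, and in \S\ref{general} we deduce Theorem \ref{finite}. All spectra are $p$-local, homology has $\F_p$ coefficients unless we say otherwise, and
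\[ q=2p-2,\qquad m=\frac{1}{2p^2-2},\qquad C=C_p,\qquad V=C\times C. \]

\section{Consequences and open questions.}\label{consequences}

We begin with Corollary \ref{sharp}. The upper bound is Theorem \ref{main}. For $p\geq5$ and $t\geq1$, Smith \cite{smith} constructed a nonzero element $\beta_t$ in the stem $d=t(2p^2-2)-2p$. It factors through the $t$th iterate of a $v_2$-self-map of $\Sph/(p,v_1)$. This complex is $K(1)$-acyclic, and the self-map is zero in homology. So $\beta_t$ lies in $\Cok_d$ and has filtration at least $t=md+2pm$, which gives the lower bound.

The second consequence is a homotopical counterpart of Lin's algebraic Kahn--Priddy theorem \cite{lin}.

\begin{cor}
Let $d,s\geq1$. Every element of $\pi_d\Sph$ of filtration at least $s$ is the image, under the transfer $\Sigma^\infty_+BC\to\Sph$, of an element of filtration at least $s-1$.
\end{cor}

\begin{proof}
The class $n_*\alpha\in\pi_d^C\Sph$ of \S\ref{norms} has tom Dieck components $\alpha$ and $j\alpha$. Its underlying class is the $p$th cup power of $\alpha$ on $S^d$, which is zero. Hence $\alpha$ is the transfer of $-j\alpha$, and Proposition \ref{filtration} applies.
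\end{proof}

We use the thick subcategory theorem, and we have not computed a value for $c_p$.

\begin{question}
What is $\limsup_{d\to\infty}(\Gamma_p(d)-md)$?
\end{question}

Our method also depends on Sullivan's splitting of $Q_0S^0$ and on the collapse of the $v_1$-periodic Adams spectral sequence of $\Sph/p$. We know no substitute for either at higher heights.

\begin{question}
Let $n\geq2$. Do the nonzero elements in the kernel of $\pi_d\Sph\to\pi_dL_n^f\Sph$ have filtration at most $d/(2p^{n+1}-2)+o(d)$?
\end{question}

\section{Adams towers and vanishing lines.}\label{towers}

In this section we set up a class of towers that can be ignored above a line, and exhibit two members of it.

\subsection{Negligible towers.}

Let $\overline H$ be the fiber of $\Sph\to H\F_p$. The Adams tower of $X$ is $F_sX=\overline H^{\sma s}\sma X$. We also use the tower
\[ \ti F_sX=\operatorname{fib}(F_sX\ra\LK X). \]
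Both are exact in $X$, and they have the same spectral sequence. The image of $\pi_d\ti F_sX\to\pi_dX$ consists of the classes of filtration at least $s$ that vanish $K(1)$-locally.

\begin{df}
For $0<\mu<1/q$ and $r\geq1$, the \emph{wedge} $W(\mu,r)$ of slope $\mu$ is the set of pairs of integers $(d,s)$ with
\[ \mu d+r\leq s\leq d/q-r. \]
A tower $(Y_s)_{s\geq0}$ is \emph{$\mu$-negligible}, with constant $r$, if $\pi_dY_{s+r}\to\pi_dY_s$ is zero for all $(d,s)\in W(\mu,r)$.
\end{df}

We may always increase $r$, and by doing so we can exclude any finite set of values of $d$. The $\mu$-negligible towers are closed under retracts, suspensions, and desuspensions. They are also closed under extensions: if the outer terms of a cofiber sequence have constant $r$, the middle term has constant $2r$.

We index the spectral sequence of a tower by filtration and stem, so that $E_1^{s,d}=\pi_d(Y_s/Y_{s+1})$. Put $D_r^{s,d}=\im(\pi_dY_{s+r-1}\to\pi_dY_s)$. The derived couples are exact sequences
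\begin{equation}\label{couple}
E_r^{s,d+1}\ra D_r^{s+1,d}\ra D_r^{s,d}\ra E_r^{s+r-1,d}\ra D_r^{s+r,d-1}.
\end{equation}

\begin{lem}\label{pages}
Suppose a tower is $\mu'$-negligible.
\begin{enumerate}
\item For each large $r$, the groups $D_r$ and $E_r$ vanish on a wedge of slope $\mu'$.
\item If some $E_r$ vanishes on a wedge of slope $\mu$, the tower is $\mu$-negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the definition and \eqref{couple}. For (2), enlarge $r$ so that (1) applies. By \eqref{couple}, the group $D_r^{s,d}$ is independent of $s$ on some wedge of slope $\mu$. For large $d$ this wedge meets the wedge of (1) in the $d$th column, so the group is zero there.
\end{proof}

\subsection{A comparison of Ext groups.}

Let $\mc A$ be the Steenrod algebra. All $\mc A$-modules are bounded below and of finite type. Let $\mc P$ be the reduced power $P^1$ if $p$ is odd, and the Milnor basis element $Sq(0,2)$ if $p=2$. We need one case of the vanishing theorem of Anderson--Davis and Miller--Wilkerson.

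\begin{thm}[\cite{ad,mw}]\label{admw}
If the Margolis homology of $N$ with respect to each of $Q_0$, $Q_1$, and $\mc P$ is zero, there is a $b$ such that $\Ext_{\mc A}^{s,t}(N,\F_p)=0$ for $s\geq m(t-s)+b$.
\end{thm}

Fix a nonzero finite complex $T$ with even cells whose cohomology has no $\mc P$-homology. For odd $p$ we take the summand of $\Sigma^\infty\mathbb{CP}^{p(p-1)}$ with cells in dimensions $q,2q,\ldots,pq$. For $p=2$ we take the eight-cell complex $DA(1)$, see \cite{mathew}. Since $T$ is rationally nontrivial, it generates the finite spectra as a thick subcategory \cite{hs}.

\begin{lem}\label{compare}
Let $N\to N'$ be a map of $\mc A$-modules that is an isomorphism on $Q_0$-homology and $Q_1$-homology. There is a $b$ such that
\[ \Ext_{\mc A}^{s,t}(N'\otimes H^*T,\F_p)\ra\Ext_{\mc A}^{s,t}(N\otimes H^*T,\F_p) \]
is an isomorphism for $s\geq m(t-s)+b$.
\end{lem}

\begin{proof}
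Add a free module to $N$ to make the map surjective. The kernel $N''$ has no $Q_0$- or $Q_1$-homology, and so neither does $N''\otimes H^*T$. The operation $\mc P$ acts on this tensor product as a derivation; for $p=2$ this is because $Q_1$ is zero on $H^*T$. So the tensor product has no $\mc P$-homology either, and Theorem \ref{admw} applies to it.
\end{proof}

\subsection{The Kahn--Priddy map.}

Let $P=\Sigma^\infty B\Sigma_p$. Let $\lambda:P\to\Sph$ be the stable cohomotopy class of the standard $p$-sheeted covering of $B\Sigma_p$, minus $p$. On the bottom cell it is $\alpha_1$, or $\eta$ if $p=2$ \cite{kp}. Define
\[ Z=\operatorname{fib}(\lambda\sma\lambda:P\sma P\ra\Sph). \]

\begin{prop}\label{Z}
The tower $F_sZ$ is $m$-negligible.
\end{prop}

\begin{proof}
Let $R$ be the cofiber of $\lambda$. Then $\Sigma Z$ is an extension of $R$ and $R\sma P$, so it suffices to treat these two spectra.

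The cohomology of $P$ has a basis $x_{kq-1},x_{kq}$ for $k\geq1$. Up to units, $Q_0x_{kq-1}=x_{kq}$ and $Q_1x_{kq-1}=x_{(k+1)q}$. So there is no $Q_0$-homology, and the $Q_1$-homology is spanned by $x_q$. In $H^*R$, the operation $P^1$ (or $Sq^2$) takes the bottom class $\iota$ to a nonzero multiple of $\Sigma x_{q-1}$. Hence $Q_1\iota$ is a nonzero multiple of $\Sigma x_q$. Therefore $H^*R$ has no $Q_1$-homology, and its $Q_0$-homology is spanned by $\iota$. It follows that the map $R\to H\Z$ of degree one induces an isomorphism on both Margolis homologies, and that both vanish for $R\sma P$.

Let $X$ be $R$ or $R\sma P$. The Adams $E_2$-page of $H\Z\sma T$ is confined to finitely many stems. By Lemma \ref{compare}, $E_2^{s,d}(X\sma T)=0$ when $d$ is large and $s\geq md+b$. By \eqref{couple}, after increasing $b$, the group $D_2^{s,d}(X\sma T)$ is independent of $s$ in this range. It is therefore isomorphic to $\lim_s\pi_dF_s(X\sma T)$. This limit is a quotient of a homotopy group of the fiber of $p$-completion, so it is $p$-divisible. As $D_2^{s,d}$ is finitely generated over $\Z_{(p)}$, it is zero.

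Thus $F_s(X\sma T)$ is $m$-negligible. The finite spectra $Y$ for which $F_s(X\sma Y)$ is $m$-negligible form a thick subcategory containing $T$, and hence containing $\Sph$.
\end{proof}

\subsection{Finite torsion spectra.}

Let $M=\Sph/p$. We quote the part of its $v_1$-banded vanishing line that we need. See \cite{miller} and \cite[\S14]{bhs} for odd $p$, and \cite[Proposition 15.8]{bhs} or \cite[Theorems 1 and 2]{chang} for $p=2$.

\begin{thm}\label{banded}
There are $\mu_0<1/q$ and constants $r,c$ such that the following hold for all large $d$.
\begin{enumerate}
\item $E_r^{s,d}(M)=E_\infty^{s,d}(M)$ whenever $s\geq\mu_0d+c$.
\item For $(d,s)\in W(\mu_0,c)$, the subgroup of $\pi_dM$ of filtration at least $s$ maps isomorphically onto $\pi_d\LK M$.
\end{enumerate}
\end{thm}

\begin{prop}\label{torsion}
If $X$ is finite and rationally trivial, the tower $\ti F_sX$ is $m$-negligible.
\end{prop}

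\begin{proof}
We first show that $\ti F_sM$ is $\mu_0$-negligible. Take $d$ large and $s\geq\mu_0d+c$. Let $\Lambda_s$ and $\Lambda_s'$ be the kernels of the maps from $\pi_dF_sM$ to $\pi_dM$ and to $\pi_dF_{s-r+1}M$. Their images in $E_1^{s,d}$ are the groups of boundaries for $E_\infty$ and for $E_r$, which agree by (1). So $\Lambda_s=\Lambda_s'+\im\Lambda_{s+1}$, and by iteration $\Lambda_s=\Lambda_s'+\im\Lambda_{s+k}$ for all $k$. The group $\pi_dF_sM$ is finite, so the last image is zero for large $k$. Hence $\Lambda_s=\Lambda_s'$. By (2) and the long exact sequence, $\pi_d\ti F_sM=\Lambda_s$ on a wedge of slope $\mu_0$. This proves the claim.

It follows that $\ti F_s(M\sma T)$ is $\mu_0$-negligible. By Lemma \ref{pages}, some page $E_{r'}(M\sma T)$ vanishes on a wedge of slope $\mu_0$.

Let $v:\Sigma^{kq}M\to M$ be the Adams self-map, where $k=1$ for odd $p$ and $k=4$ for $p=2$. It has filtration $k$, and the class in $\Ext^k_{\mc A}(H^*M,H^*M)$ that detects it acts as a unit times $v_1^k$ over the exterior algebra on $Q_1$. Represent this class by a map from the $k$th syzygy of $H^*M$ to a suspension of $H^*M$. That map is an isomorphism on $Q_1$-homology, and neither module has $Q_0$-homology. By Lemma \ref{compare}, the map of spectral sequences
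\[ v:E_*^{s,d}(M\sma T)\ra E_*^{s+k,d+kq}(M\sma T) \]
is an isomorphism on $E_2$ above a line of slope $m$. The same then holds on $E_{r'}$, with a larger intercept.

The translation $(d,s)\mapsto(d+kq,s+k)$ fixes $d/q-s$, and increases both $s-md$ and $s-\mu_0d$. So its iterates carry each point of a suitable wedge of slope $m$ into the wedge where $E_{r'}$ vanishes. Therefore $E_{r'}(M\sma T)$ vanishes on a wedge of slope $m$, and $\ti F_s(M\sma T)$ is $m$-negligible by Lemma \ref{pages}. Finally, $M\sma T$ generates the thick subcategory of finite rationally trivial spectra.
\end{proof}

\section{The norm and Adams filtration.}\label{norms}

For a finite group $\Gamma$, let $N^\Gamma Y$ be the norm of the spectrum $Y$ \cite{hhr}. It is a genuine $\Gamma$-spectrum with underlying spectrum $Y^{\sma\Gamma}$. Applying $N^\Gamma$ to maps $\Sph\to Y$ gives a natural pointed map
\[ n:\Omega^\infty Y\ra\Omega^\infty(N^\Gamma Y)^\Gamma. \]

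\begin{df}
For a space $B$, the tom Dieck splitting reads
\[ (N^C\Sigma^\infty_+B)^C\simeq\Sigma^\infty_+B\vee\Sigma^\infty_+(B^p)_{hC}. \]
The \emph{James--Hopf invariant} $j:Q(B_+)\to Q((B^p)_{hC+})$ is the second component of $n$.

The fixed points $\Sph^\Gamma$ split as a wedge of suspension spectra of classifying spaces. Collapsing each of these spaces to a point gives a map $\Sph^\Gamma\to\Sph$. We let $\sigma_\Gamma:QS^0\to QS^0$ be its composite with $n$, and we write $\sigma=\sigma_V$.
\end{df}

These are maps of spaces, so it is not formal that they interact well with the stable Adams filtration. Write $\Psi(X)=(N^CX)^C$. Isotropy separation gives a natural cofiber sequence
\[ X^{\sma p}_{hC}\ra\Psi(X)\overset{\Phi}\ra X. \]

\begin{lem}\label{negative}
Suppose $H_iX=0$ for $i\geq0$. If $f:X\to X'$ is zero in homology, then so is $\Psi(f)$.
\end{lem}

\begin{proof}
The $H\F_p$-module $H\F_p\sma X^{\sma p}_{hC}$ is a functor of the $H\F_p$-module $H\F_p\sma X$. So the extended power preserves maps that are zero in homology, and also maps that are injective in homology. It therefore suffices to show that $H_*X^{\sma p}_{hC}\to H_*\Psi(X)$ is onto. Equivalently, the boundary map $\partial:H_*X\to H_{*-1}X^{\sma p}_{hC}$ is injective.

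First let $X=S^{-k}$ with $k\geq1$. The diagonal $S^k\to(S^k)^{\sma p}$ induces a map $a:\Sigma^k\Psi(S^{-k})\to\Psi(\Sph)$ that commutes with $\Phi$. The diagonal is nonequivariantly null, so the composite of $a$ with the restriction $\Psi(\Sph)\to\Sph$ is null. Now $H_0\Psi(\Sph)$ is the Burnside ring of $C$ modulo $p$. On it $\Phi$ counts fixed points and restriction counts all points, so the two maps agree. Hence $\Phi:\Psi(S^{-k})\to S^{-k}$ is zero in homology, and $\partial$ is injective for $S^{-k}$.

The map $S^{-k}\to\Sigma^{-k}H\F_p$ is injective in homology, so $\partial$ is nonzero on the bottom class of $\Sigma^{-k}H\F_p$. Every nonzero $x\in H_{-k}X$ is carried to this class by some map $X\to\Sigma^{-k}H\F_p$. By naturality $\partial x\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{filtration}]
Let $Y=\Sigma^\infty_+B$, and let $\alpha\in\pi_dY$ have filtration at least $s\geq2$. Lift $\alpha$ to $F_sY$ and let $\alpha'$ be the image of the lift in $\pi_dF_{s-1}Y$. The mod $p$ Hurewicz image of $\alpha'$ is zero.

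The integral homology of each of $Y$ and $\overline H$ is $\Z_{(p)}$ in degree zero, and is killed by $p$ in all other degrees. By the K\"unneth theorem the same is true of $F_{s-1}Y$. So the integral Hurewicz image of $\alpha'$ is zero as well.

Give each $F_iY$ a minimal cell structure, and let $Y_i$ be its $(d-1)$-skeleton. Then $\alpha'$ compresses into $Y_{s-1}$, and $\alpha$ factors as
\[ S^d\ra Y_{s-1}\ra Y_{s-2}\ra\cdots\ra Y_0\ra Y. \]
By minimality $H_*Y_i$ injects into $H_*F_iY$. So the $s-1$ maps $Y_{i+1}\to Y_i$ are zero in homology. Desuspend $d$ times and apply Lemma \ref{negative} to each of them. We find that the class $N^C(\Sigma^{-d}\alpha)\in\pi_0\Psi(\Sigma^{-d}Y)$ has filtration at least $s-1$.

By naturality, $n_*\alpha$ is the diagonal $S^d\to(S^d)^{\sma p}$ followed by $N^C\alpha$. So it is the image of the class just considered under the map of spectra $\Sigma^d\Psi(\Sigma^{-d}Y)\to\Psi(Y)$ induced by the diagonal. Hence $n_*\alpha$, and its component $j\alpha$, have filtration at least $s-1$.
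\end{proof}

\section{A combinatorial description of the operations.}\label{combinatorial}

In this section we reduce statements about our operations to statements about finite sets, and then prove them by counting.

\subsection{Reduction to Burnside rings.}

Let $\mc Q$ be the $p$-localization of $Q_0S^0$. For a finite $p$-group $G$, let $\hat I(G)$ be the $p$-completion of the augmentation ideal of the Burnside ring $A(G)$. The Segal conjecture \cite{carlsson} gives
\[ [BG,\mc Q]\cong\hat I(G). \]
An element $x$ of this group has a \emph{mark} $x_K\in p\Z_p$ at each subgroup $K\leq G$, which counts $K$-fixed points. A sequence in $\hat I(G)$ tends to zero if and only if all of its marks do. We write $x^\sharp:\Sigma^\infty BG\to\Sph$ for the map adjoint to $x$.

\begin{lem}\label{detect}
Let $\alpha\in\pi_d\mc Q$. There are a finite $p$-group $G$, a map $\xi:BG\to\mc Q$, and a class $a\in\pi_d\Sigma^\infty BG$ such that
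\[ f_*\alpha=(f\xi)^\sharp\circ a \]
for every pointed map $f:\mc Q\to\mc Q$. If $\alpha$ comes from a retract of $\mc Q$, we may choose $\xi$ to factor through that retract.
\end{lem}

\begin{proof}
By the Barratt--Priddy--Quillen theorem, $B\Sigma_\infty\to Q_0S^0$ is a stable equivalence. So the stable class of $\alpha:S^d\to\mc Q$ comes from some $B\Sigma_k$, and by transfer from a Sylow $p$-subgroup $G$. This gives $\xi$ and $a$. For the last claim, compose $\xi$ with the retraction.
\end{proof}

The norm of the transfer of a finite covering, restricted to the diagonal of the base, is the equivariant transfer of the fiberwise power. The tom Dieck splitting separates this power according to isotropy. So for a finite $G$-set $X$ we have the usual formulas (cf.\ \cite{segal})
\[ \sigma_\Gamma(X)=X^\Gamma/\Gamma,\qquad j(X)=(X^p\smallsetminus X)/C, \]
where $X^\Gamma$ is the set of maps $\Gamma\to X$. The second formula also holds for coverings equipped with a map to $B$.

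Identities between such operations extend from $G$-sets to $\hat I(G)$. Indeed, each term in the expansion of the norm of a sum involves at most $|\Gamma|$ of the summands. So our operations and their composites are polynomial maps of abelian groups, meaning that their differences of high order vanish. A polynomial map $f$ that vanishes on $G$-sets vanishes on $A(G)$. It is also $p$-adically continuous, because $f(x+ty)-f(x)$ is a combination of boundedly many of the coefficients $\binom t1,\binom t2,\ldots$ for $t\in\Z$.

\subsection{The Brauer relation.}

Consider the element
\[ \beta=[V/1]-\sum_{|L|=p}[V/L]+p\,[V/V]\in A(V). \]
Its marks at all proper subgroups are zero. So it restricts to zero on every cyclic subgroup, and its permutation character is zero.

\begin{lem}\label{factor}
The map $p\beta:\Sigma^\infty_+BV\to\Sph$ factors through $Z$.
\end{lem}

\begin{proof}
The class $\beta$ is invariant under automorphisms of $V$, so it extends uniquely to $B\Sigma_p\times B\Sigma_p$. It vanishes on both axes, so it comes from a map $b:P\sma P\to\Sph$. It vanishes on the diagonal, so $b\Delta=0$, where $\Delta:P\to P\sma P$ is the reduced diagonal.

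In $A(C)$ we have $([C]-p)^2=-p([C]-p)$, and therefore $(\lambda\sma\lambda)\Delta=-p\lambda$. Let $e$ be the self-map $p+\Delta\circ(\lambda\sma1)$ of $P\sma P$. Then $(\lambda\sma\lambda)e=0$, so $e$ factors through $Z$. Since $be=pb$, so does $pb$.
\end{proof}

Regard $V$ as the subgroup of $C\wr C$ generated by the diagonal copy of $C$ and the copy that permutes the factors.

\begin{df}
Let $\kappa$ be the composite
\[ QS^0\overset{j}\ra Q(BC_+)\overset{j}\ra Q(B(C\wr C)_+)\overset{\text{transfer}}{\ra}Q(BV_+)\overset{\beta}\ra QS^0. \]
\end{df}

\begin{prop}\label{kappa}
On $\pi_d\Sph$ with $d\geq1$, we have $\kappa=p\sigma$.
\end{prop}

\begin{proof}
Let $X$ be a finite $G$-set. Write the elements of $X^V$ as $y=(y_1,\ldots,y_p)$ with $y_i\in X^p$. Let $c$ generate the diagonal copy of $C$, and let $t\in V$ shift the index $i$. By the formula for $j$, we have $\kappa(X)=\beta\times_VU$. Here $U\subset X^V$ consists of those $y$ for which no $y_i$ is constant and the $y_i$ do not all lie in one $C$-orbit.

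We claim that $\beta\times_VU=\beta\times_VX^V$. Consider a $(G\times V)$-orbit with stabilizer $S$. Let $V_1$ be the projection of $S$ to $V$, and let $V_0=S\cap V$. The contribution of this orbit depends additively on the virtual $V_1/V_0$-set $\beta/V_0$. That set has permutation character zero, so it is zero when $V_1/V_0$ is cyclic.

It remains to show that a point $y$ with $V_1=V$ and $V_0=1$ lies in $U$. There is a $g\in G$ with $gy_i=y_{i+1}$ for all $i$. If one $y_i$ were constant, all would be, and $c$ would fix $y$. If $y_2=c^ky_1$, then applying $g$ gives $y_{i+1}=c^ky_i$ for all $i$, so that $ty=c^ky$. Both contradict $V_0=1$. This proves the claim.

For each $L\leq V$ of order $p$ we have $X^V/L\cong\sigma_C(X^p)$. So
\[ \kappa(x)=x^{p^2}-(p+1)\,\sigma_C(x^p)+p\,\sigma(x) \]
for all $G$-sets, and hence for all $x\in\hat I(G)$. By Lemma \ref{detect} the same identity holds on $\pi_d\mc Q$. Cup products vanish on a sphere, so only the last term remains.
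\end{proof}

\subsection{Iteration on the cokernel of $J$.}

We use the following classical theorem. The splitting is due to Sullivan, see \cite{may}, and the acyclicity to Hodgkin and Snaith \cite{hodgkin}.

\begin{thm}\label{sullivan}
The space $\mc Q$ has a retract $\mc C$ whose reduced $K(1)$-homology is zero, and for which $\pi_d\mc C=\Cok_d$ when $d\geq2$.
\end{thm}

\begin{lem}\label{marks}
Let $K\leq G$ and let $|\operatorname{Hom}(K,C)|=p^r$. For $x\in\hat I(G)$,
\[ \sigma(x)_K=x_K+f_r(x_K)+g_K(x). \]
Here $g_K$ is a rational polynomial without constant term in the marks at proper subgroups of $K$, and
\[ f_r(t)=\frac{p+1}{p}\bigl(t^p-p^rt\bigr)+\frac1{p^2}\bigl(t^{p^2}-(p+1)p^rt^p+p^{2r+1}t\bigr). \]
\end{lem}

\begin{proof}
It suffices to treat a $G$-set $X$. For $\Gamma=C$ or $V$, let $U_\Gamma$ be the set of points of $X^\Gamma$ with trivial stabilizer in $\Gamma$. Then
\[ \sigma(X)=X+(p+1)\,U_C/C+U_V/V. \]
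Since $\Gamma$ acts freely on $U_\Gamma$, the number of $K$-fixed points of $U_\Gamma/\Gamma$ is $|\Gamma|^{-1}\sum_\phi|U_\Gamma^\phi|$. The sum is over homomorphisms $\phi:K\to\Gamma$, and the superscript denotes fixed points of the graph of $\phi$. Write $\phi_L$ for the composite of $\phi$ with $\Gamma\to\Gamma/L$. M\"obius inversion over the subgroups $L\leq\Gamma$ gives
\[ |U_\Gamma^\phi|=\sum_L\mu(1,L)\,\bigl|(X^{\Gamma/L})^{\phi_L}\bigr|=\sum_L\mu(1,L)\,(x_{\ker\phi_L})^{[\Gamma/L\,:\,\im\phi_L]}. \]
The mark $x_K$ occurs only when $\phi_L$ is trivial, which happens for $|L|^r$ choices of $\phi$. Since $\mu(1,L)$ is $1,-1,p$ for $L$ of order $1,p,p^2$, these terms add up to $f_r(x_K)$.
\end{proof}

If $K$ is not cyclic then $r\geq2$, and inspection of the formula gives
\begin{equation}\label{contract}
f_r(t)\in pt\,\Z_p\qquad\text{for all } t\in 2p\Z_p.
\end{equation}
When $p$ is odd, every mark lies in $2p\Z_p$. When $p=2$ we need one more fact.

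\begin{lem}\label{two}
Let $p=2$ and let $K$ be a noncyclic $2$-group. Suppose that $x^{(k)}\in\hat I(K)$ is a sequence of elements that vanish in $(\LK\Sph)^0(BK)$, and that its marks at all proper subgroups tend to zero. Then $x^{(k)}_K\in4\Z_2$ for large $k$.
\end{lem}

\begin{proof}
In $K(1)$-local spectra the norm map from homotopy orbits to homotopy fixed points is an equivalence \cite{hovey}. Inverting it and collapsing $BK$ gives a homomorphism
\[ {\textstyle\int}:(\LK\Sph)^0(BK)\ra\pi_0\LK\Sph=\Z_2\oplus\Z/2\cdot\varepsilon. \]
It takes $[K/L]$ to the $K(1)$-local cardinality of $BL$. By a theorem of Carmeli and Yuan \cite[Theorem A]{cy}, this cardinality is $1+\log_2|L|\cdot\varepsilon$. The induced map $\int$ on $\hat I(K)$ is a homomorphism of finitely generated $\Z_2$-modules, so it is continuous and $\Z_2$-linear.

Let
\[ w=\sum_Ln_L[K/L],\qquad n_L=\frac{2\mu(L,K)}{[K:L]}, \]
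where $L$ runs over the subgroups containing the Frattini subgroup. If $[K:L]=2^i$ then $n_L=(-1)^i2^{1+\binom i2-i}$. This is an integer, it equals $-1$ for $i=1$, and it is even for $i\geq3$. The mark of $w$ is $2$ at $K$ and zero at every proper subgroup. In particular the permutation character of $w$ is zero, so $\sum n_L=0$. There is an odd number of subgroups of index two. Hence
\[ {\textstyle\int}w=\sum_Ln_L\log_2[K:L]\cdot\varepsilon=\varepsilon. \]

If the conclusion failed, then by compactness a subsequence of $x^{(k)}$ would converge to $uw$ for some $u\in\Z_2^\times$. This is impossible, since $\int x^{(k)}=0$ and $\int uw=\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unipotent}]
Let $\alpha\in\Cok_d$. Choose $G$, $\xi$, and $a$ as in Lemma \ref{detect}, with $\xi$ factoring through $\mc C$. Let $\rho:\mc Q\to\mc Q$ be the map $x\mapsto x-\sigma(x)$, and put $x^{(k)}=\rho^k\xi\in\hat I(G)$. Then
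\[ (1-\sigma)^k\alpha=(x^{(k)})^\sharp\circ a. \]
Since $\pi_d\Sph$ is a finite $p$-group, it suffices to show that $x^{(k)}\to0$.

Each $x^{(k)}$ factors through $\mc C$. So it vanishes in the $\LK\Sph$-cohomology of $BG$, and hence in its $p$-complete $K$-theory. By Atiyah's completion theorem \cite{atiyah} its permutation character is zero. That is, its marks at cyclic subgroups are zero.

Now let $K$ be noncyclic, and assume by induction that the marks at proper subgroups of $K$ tend to zero. Put $t_k=x^{(k)}_K$. By Lemma \ref{marks},
\[ t_{k+1}=-f_r(t_k)-g_K(x^{(k)}),\qquad g_K(x^{(k)})\to0. \]
For large $k$ we have $t_k\in2p\Z_p$, using Lemma \ref{two} if $p=2$. Then \eqref{contract} gives
\[ |t_{k+1}|_p\leq\max\bigl(|t_k|_p/p,\ |g_K(x^{(k)})|_p\bigr), \]
and so $t_k\to0$.
\end{proof}

\section{Proof that the cokernel of $J$ lies below the line.}\label{proof}

We first bound the order of the classes above the line, and then show that they are divisible.

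\begin{prop}\label{exponent}
There is an $r$ such that, for $(d,s)\in W(m,r)$, every $\alpha\in\Cok_d$ of filtration at least $s$ satisfies $p^2\alpha=0$.
\end{prop}

\begin{proof}
Let $r_0$ be a constant for the tower $F_sZ$, as in Proposition \ref{Z}, and put $r=2r_0+2$. Apply Proposition \ref{filtration} twice. The class $jj\alpha$ has filtration at least $s-2$, and so does its transfer to $BV$. By Lemma \ref{factor}, $p\kappa(\alpha)$ is the image of a class $z\in\pi_dZ$ of filtration at least $s-2$. The pair $(d,s-2-r_0)$ lies in $W(m,r_0)$, so $z=0$. Now Proposition \ref{kappa} gives
\[ \sigma(p^2\alpha)=p\,\kappa(\alpha)=0, \]
and Proposition \ref{unipotent} gives $p^2\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enlarge the number $r$ of Proposition \ref{exponent} so that it is also a constant for the tower $\ti F_s(\Sph/p^2)$. This is possible by Proposition \ref{torsion}.

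Let $(d,s)\in W(m,r)$, and let $\alpha\in\Cok_d$ have filtration at least $s+r$. Lift $\alpha$ to $\pi_d\ti F_{s+r}\Sph$, and let $y$ be the image of the lift in $\pi_d\ti F_s\Sph$. In the exact sequence
\[ \pi_d\ti F_s\Sph\overset{p^2}\ra\pi_d\ti F_s\Sph\ra\pi_d\ti F_s(\Sph/p^2), \]
the class $y$ maps to zero. So $y=p^2y'$. The image $\alpha'$ of $y'$ in $\pi_d\Sph$ lies in $\Cok_d$ and has filtration at least $s$. By Proposition \ref{exponent}, $\alpha=p^2\alpha'=0$.

For large $d$ we may take $s=\lceil md\rceil+r$, which gives $\Gamma_p(d)\leq md+2r$. The finitely many remaining groups $\Cok_d$ are finite, and each of their nonzero elements has finite filtration. We choose $c_p\geq2r$ large enough to cover them.
\end{proof}

\section{A generalization to all finite spectra.}\label{general}

Detection by $K$-theory does not pass formally through cofiber sequences, because a lift of a class may have lower filtration than the class. Proposition \ref{torsion} controls this loss when the cofiber is torsion, and that is enough.

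\begin{proof}[Proof of Theorem \ref{finite}]
Choose a rational equivalence $X'\to X$ from a finite wedge of spheres. Its cofiber $X''$ is finite and rationally trivial. By Proposition \ref{torsion} and Theorem \ref{main}, there is an $r$ such that both maps
\[ \pi_d\ti F_{s+r}X''\ra\pi_d\ti F_sX'',\qquad \pi_d\ti F_sX'\ra\pi_dX' \]
are zero for $(d,s)\in W(m,r)$. By exactness, the image of $\pi_d\ti F_{s+r}X$ in $\pi_d\ti F_sX$ comes from $\pi_d\ti F_sX'$. It therefore maps to zero in $\pi_dX$. Taking $s=\lceil md\rceil+r$ proves the bound for large $d$.

The map $\pi_*X\to\pi_*\LK X$ is rationally injective, since this is true for $X'$. So its kernel is finite in every degree, and the finitely many remaining degrees are covered by enlarging $c$.
\end{proof}

\end{document}
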